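\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\db}{\bar\partial}
\newcommand{\Edge}{\mathrm{Edge}_\beta}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Edge Universality of the Planar Coulomb Gas for $\beta<2$}
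\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every inverse temperature $0<\beta<2$, the planar Coulomb gas has a microscopic limit at the boundary of its droplet. The limit is the same at every boundary point and for every regular potential whose droplet is a smooth Jordan domain. The proof carries the exponentially weighted energy estimate of Nazar and Ortner from the Thomas--Fermi--von Weizs\"acker equations to a $\db$-equation on configuration space.

We also obtain a rate of convergence for all correlation functions, the neutrality of the edge, and Jancovici's inverse square law for correlations along the edge, with its exact constant.
\end{abstract}

\maketitle

\section{Introduction}

The planar Coulomb gas at inverse temperature $\beta$ in a potential $Q$ is the probability measure
\begin{equation}\label{eq:gas}
d\PP_N^Q(Z)=\frac1{\mathcal Z}\prod_{i<j}|z_i-z_j|^\beta\prod_{j=1}^Ne^{-\beta NQ(z_j)}\,dZ,\qquad Z\in\C^N .
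\end{equation}
For large $N$ the particles fill a compact set $S$, the droplet, with density $Nm$. A basic question is whether the configuration, seen at the interparticle scale $N^{-1/2}$, has a limit that is independent of $Q$. For $\beta=2$ the gas is determinantal. The limit at the boundary of $S$ is then explicit \cite{FH}, and its universality is a theorem of Hedenmalm and Wennman \cite{HW}; see also \cite{AKM,CW}.

For other $\beta$, macroscopic fluctuations are well understood \cite{LS,BBNY}. Recently Boursier and Lebl\'e \cite{BL} proved exponential decay of correlations for $\beta\le2$ and constructed the infinite-volume limit that describes the bulk. At the edge, limit points exist along subsequences \cite{Th}, and their description is one of the open questions in \cite{Le}. To our knowledge, convergence there was not known for any $\beta\neq2$, even for $Q=|z|^2/2$. The edge differs from the bulk in an essential way, because correlations along it are predicted to decay only like an inverse square \cite{Ja,FJ}.

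This paper settles the edge problem for $\beta<2$ and smooth Jordan droplets. The precise statement is Theorem \ref{thm:main}.

\begin{theorem*}
For every $0<\beta<2$ there is a point process $\Edge$ with the following property. Let $Q$ be smooth and confining. Suppose that its droplet $S$ is a smooth Jordan domain and equals the coincidence set, and that $\Delta Q>0$ on $S$. If $\zeta\in\partial S$ has outer unit normal $n$, then the configuration
\[
\big\{\sqrt{Nm(\zeta)}\;\bar n\,(z_j-\zeta)\big\}_{j\le N}
\]
converges in law to $\Edge$. For local Lipschitz observables the error is $O(N^{-1/4+\varepsilon})$.
\end{theorem*}

Corollary \ref{cor:neutral} shows that $\Edge$ carries no net surface charge. Theorem \ref{thm:janco} proves Jancovici's law for general local observables. For the truncated pair correlation it reads, in the weak sense,
\[
\rho_2^T(x,x'+iy)=-\frac{\rho_1'(\re x)\,\rho_1'(\re x')}{2\pi^2\beta\,y^2}+O(|y|^{-3}),
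\]
where $\rho_1$ is the density profile. Such asymptotics were known in the determinantal case \cite{FJ,AC}.

Our starting point is the method of Nazar and Ortner \cite{NO}. They test an equation with $\xi^2$ times its solution, use the structure of the Coulomb coupling to dispose of it, and absorb the error $|\nabla\xi|^2$ into a mass term when $\xi$ is an exponential weight. We do the same for a $\db$-equation on $\C^N$, giving the $j$th component of the gradient the weight $\xi(z_j)$. The logarithmic interaction is pluriharmonic away from collisions, collisions have a favourable sign when $\beta<2$, and the equilibrium density supplies the mass. The outcome is exponential locality \emph{modulo holomorphic functions}, and these functions carry the slow modes of the edge.

Two further observations deal with the slow modes. First, for radial $Q$ holomorphic functions have no negative angular frequencies. Correlations along the edge are therefore, up to a local term, the Hilbert transform of an exponentially localised function. Second, a general droplet can be deformed into a radial one while its length $\int_{\partial S}\sqrt m\,ds$ stays fixed. Such a deformation acts on the edge as an isometry, so all the strain falls on the bulk, where it is screened.

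Section \ref{sec:model} describes the model, Section \ref{sec:main} states the main results, and Section \ref{sec:app} gives applications. Section \ref{sec:out} discusses what remains open. All proofs are in Section \ref{sec:proofs}.

\begin{remark}
Several ingredients come from earlier work. Representing a covariance by an equation for a gradient is due to Helffer and Sj\"ostrand \cite{HS}. Multiplication by the Vandermonde determinant, the $\db$ spectral gap, and the orthogonality of holomorphic and antiholomorphic functions were used by Chafa\"i \cite{Ch} and Suzuki \cite{Su} to prove Poincar\'e inequalities at $\beta=2$. Ward identities and transport are used as in \cite{AHM,LS,BBNY}. Proposition \ref{prop:unif} is close to results of \cite{Am,LLZ}. Proposition \ref{prop:gap} is a continuous instance of the spectral gap for log-concave polynomials \cite{ALOV}. Theorem \ref{thm:screen} expresses screening in the bulk, the phenomenon established in \cite{BL}. We prove these three auxiliary statements in the finite-$N$ form that we need.
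\end{remark}

\section{The Coulomb Gas}\label{sec:model}

Throughout, $0<\beta<2$ is fixed and $N$ is large. We write $\jz=1+|z|$, and $B(z,r)$ for an open disc, with $B_r=B(0,r)$.

Let $S$ be the closure of a Jordan domain with $C^\infty$ boundary $\Gamma$. Put
\[
d=\dist(\cdot,S),\qquad d_\Gamma=\dist(\cdot,\Gamma),\qquad S_s=\{z\in S: d_\Gamma(z)>s\}.
\]

\begin{definition}
A potential is \emph{regular} if, up to a constant, $Q=V+U$, where
\begin{enumerate}
\item $V(z)=\int_S\log|z-y|\,m(y)\,dy$, with $m\in C^\infty(S)$, $m>0$ and $\int_Sm=1$;
\item $U=0$ on $S$, $U$ is smooth on $\overline{\C\setminus S}$, and $U\ge c\log(1+d^2)$;
\item $U=\pi m(\zeta)d^2+O(d^3)$ along the outer normal at each $\zeta\in\Gamma$.
\end{enumerate}
\end{definition}

Both $V$ and $U$ are locally $C^{1,1}$. The potentials in the introduction are regular, where ``confining'' means $\liminf_{z\to\infty}Q/\log|z|>1$. Indeed, take $m=\Delta Q/2\pi$. The coincidence set is the set where $Q-V$ is minimal, so $U>0$ off $S$. There $\Delta U=\Delta Q$, with zero Cauchy data on $\Gamma$. The \emph{Ginibre potential} is $|z|^2/2$, with $S=\overline{B_1}$ and $m=1/\pi$.

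\begin{definition}
Let $r,p\ge1$. An \emph{observable} of radius $r$ and order $p$ is a real function $F$ of point configurations that depends only on the points in $B_r$, is locally Lipschitz on $\C^k$ for every $k$, and satisfies
\[
|F|+\sum_j|\nabla_jF|\le(1+n_r)^p,
\]
where $n_r$ is the number of points in $B_r$. For $\zeta\in\Gamma$ with outer unit normal $n$ we set
\[
F_\zeta(Z)=F\big(\{\sqrt{Nm(\zeta)}\,\bar n\,(z_j-\zeta)\}_{j\le N}\big).
\]
\end{definition}

Unless $r$ is said to be fixed, our estimates are uniform over $r\le\log^4N$. Constants may depend on $\beta$, $p$ and $Q$, and they are uniform along the smooth families of potentials used below. We write $a\prec b$ if $|a|\le C_\varepsilon N^\varepsilon b$ for every $\varepsilon>0$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. Functions $G,H$ on $\C^N$ are always symmetric, $\|G\|$ is the norm in $L^2(\PP^Q_N)$, and
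\[
\nu=\sum_j\delta_{z_j}-Nm\one_S .
\]

\section{Main Results}\label{sec:main}

\subsection{Uniform estimates}
We begin with two a priori bounds, in which logarithmic losses are harmless.

\begin{proposition}\label{prop:unif}
Let $Q$ be regular. Outside an event of negligible probability, $d(z_j)\le N^{-1/2}\log N$ for all $j$, and simultaneously for all $f\in C_c^2(\C)$,
\begin{equation}\label{eq:rigid}
|\nu(f)|\le C\log^2N\,\|\Delta f\|_{L^1}+N^{-\log N}\|\Delta f\|_{\infty}.
\end{equation}
In particular, every disc of radius $s\in[N^{-1/2},1]$ holds at most $C(Ns^2+\log^2N)$ particles.
\end{proposition}

Let $\E_j$ be the conditional expectation given all particles except $z_j$.

\begin{proposition}\label{prop:gap}
On symmetric functions, $\mathcal L=\sum_j(1-\E_j)$ has spectrum in $\{0\}\cup[1,\infty)$, and its kernel consists of the constants. Hence
\begin{equation}\label{eq:var}
\Var G\le N\|G-\E_1G\|^2,\qquad \Var\nu(f)\le\E\sum_j|f(z_j)|^2 .
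\end{equation}
\end{proposition}

\subsection{Locality}
For any regular potential, the bulk is exponentially decoupled from the edge.

\begin{theorem}\label{thm:screen}
Let $Q$ be regular and $s>0$. If $G$ depends only on the particles outside $S_s$, and $H$ only on those in $S_{2s}$, then
\[
|\Cov(G,H)|\le N^Ce^{-cs\sqrt N}\,\|G\|_\infty\big(\|H\|_\infty+\|\nabla H\|_\infty\big).
\]
\end{theorem}

For radial potentials we can also separate two parts of the edge, at an algebraic rate.

\begin{theorem}\label{thm:radial}
Let $Q$ be regular, smooth and radial, with $S=\overline{B_1}$ and $\inf_\C\Delta Q>0$. Fix $c_0>0$. If $F$ is an observable and $G$ depends only on the particles outside $B(1,c_0)$, then
\[
\Cov(F_1,G)\prec N^{-1/2}(\Var G)^{1/2}.
\]
\end{theorem}

\subsection{Edge universality}

\begin{theorem}\label{thm:main}
There is a point process $\Edge$, depending only on $\beta$, such that for every regular $Q$, every $p$ and every $\varepsilon>0$,
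\begin{equation}\label{eq:main}
\sup_{\zeta\in\Gamma}\big|\E_N^QF_\zeta-\E_{\Edge}F\big|\le CN^{-1/4+\varepsilon}
\end{equation}
for all observables $F$ of order $p$ and radius at most $\log^4N$. The process $\Edge$ is invariant under translations by $i\mathbb R$.
\end{theorem}

\section{Applications}\label{sec:app}

\subsection{Correlation functions and neutrality}
If $f$ is Lipschitz with compact support in $\C^k$, the sum of $f$ over distinct $k$-tuples is a multiple of an observable. Thus all rescaled correlation functions converge weakly, at the rate \eqref{eq:main}. The next statement locates the edge. Note that a net surface charge would contribute a term of order $r$.

\begin{corollary}\label{cor:neutral}
For $f\in C_c^2(B_1)$, as $r\to\infty$,
\[
\E_{\Edge}\sum_jf(x_j/r)=r^2\int_{\re x<0}f(x)\,dx+O(r^{1/2}).
\]
\end{corollary}

\subsection{Correlations along the edge}
For a $C^1$ observable let $\partial_\perp F=\sum_j\partial F/\partial(\re x_j)$. This is its response to a normal displacement of the whole configuration.

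\begin{theorem}\label{thm:janco}
Let $F,G$ be $C^1$ observables of fixed radius. For the Ginibre potential put $R=\sqrt{N/\pi}$ and $y=2R|\sin(\theta/2)|$. Then, uniformly in $N$ and $y\ge1$,
\begin{equation}\label{eq:jancoN}
\Cov(F_1,G_{e^{i\theta}})=-\frac{\E(\partial_\perp F)_1\;\E(\partial_\perp G)_1}{2\pi^2\beta\,y^2}+O(y^{-3}).
\end{equation}
Under $\Edge$, as $|y|\to\infty$,
\begin{equation}\label{eq:janco}
\Cov\big(F,G(\cdot-iy)\big)=-\frac{\E\,\partial_\perp F\;\E\,\partial_\perp G}{2\pi^2\beta\,y^2}+O(|y|^{-3}).
\end{equation}
\end{theorem}

\begin{remark}
By Corollary \ref{cor:neutral}, the intensity of $\Edge$ is not invariant under real translations. Hence $\E\,\partial_\perp F\ne0$ for some linear statistic, and the exponent in \eqref{eq:janco} is sharp.
\end{remark}

\section{Conclusion and Outlook}\label{sec:out}

For $\beta<2$ the edge of a regular droplet is described by a single point process, whose long-range correlations are those of a fluctuating boundary. The restriction on $\beta$ enters three times: in the sign of the collision term in Lemma \ref{lem:weight}, in the negative type of $|x-y|^\beta$, and in the local integrability of $|z|^{-\beta}$. The method says nothing about $\beta>2$, which includes the Laughlin states \cite{CFTW}. We have not treated droplets with holes or several components, singular boundary points, or hard walls. The case $\beta=2$ suggests that the true rate in \eqref{eq:main} is $N^{-1/2}$.

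\section{Proofs}\label{sec:proofs}

The four subsections treat in turn the uniform estimates, locality, edge universality and the applications.

\subsection{Proofs of the uniform estimates}
Normalise $Q=V+U$ and put
\[
h(z)=NV(z)-\sum_j\log|z-z_j|,\qquad h_j(z)=h(z)+\log|z-z_j|.
\]
The function $h_j$ does not involve $z_j$. The conditional density of $z_j$ is
\[
q_j=I_j^{-1}e^{-\beta NU-\beta h_j},\qquad I_j=\int e^{-\beta NU-\beta h_j}.
\]

\begin{lemma}\label{lem:pot}
For every configuration,
\begin{equation}\label{eq:BM}
e^{-\beta h_j(z)}\le CN^2I_j\jz^{-\beta},\qquad\text{so}\qquad q_j\le CN^2e^{-\beta NU}\le CN^2\jz^{-3}.
\end{equation}
Let $T\ge N$. Outside an event of probability $N^C/T$, the discs $B(z_j,T^{-3})$ are disjoint, $|z_j|\le T$, $I_j\le T^C$, and
\begin{equation}\label{eq:h}
|h(z)|\le C\log T+\sum_j\one_{B(z_j,T^{-3})}(z)\log\frac1{|z-z_j|}.
\end{equation}
\end{lemma}

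\begin{proof}
Let $x\in S$. On $B(x,1/N)$ the function $NV$ varies by $O(1)$, and $NU=O(1)$. The sub-mean value inequality for $\prod_{k\ne j}|z-z_k|^\beta$ therefore gives $e^{-\beta h_j(x)}\le CN^2I_j$. Fix $x_0\in S$. Both $-h_j$ and $-h_j+\log|z-x_0|$ are subharmonic and bounded above on $\C\setminus S$. The maximum principle yields \eqref{eq:BM}.

By \eqref{eq:BM}, outside an event of probability $N^C/T$ we have, for all $j\ne k$,
\[
|z_j|\le T,\qquad |z_j-z_k|\ge T^{-1},\qquad q_j(z_j)\ge T^{-3}.
\]
For the last condition we use that $\{z\in B_T:q_j(z)<T^{-3}\}$ has conditional probability at most $\pi/T$.

Let $h_*=\inf h$. Since $h(\infty)=0$, we have $h_*\le0$. From \eqref{eq:BM},
\[
e^{-\beta h_*}\le T^CI_j\le T^{C+3}e^{-\beta h_j(z_j)}.
\]
On $B(z_j,T^{-3})$ we have $|\nabla h_j|\le CNT$, so $h_j\le h_*+C\log T$ there. Outside these discs $h$ is bounded and subharmonic, hence $h\le h_*+C\log T$. Letting $z\to\infty$ gives $h_*\ge-C\log T$, and \eqref{eq:h} follows. Finally,
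\[
I_j\le e^{-\beta h_*}\int e^{-\beta NU}|z-z_j|^{-\beta}\,dz\le T^C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unif}]
The first claim follows from \eqref{eq:BM} and $U\ge c\log(1+d^2)$. For \eqref{eq:rigid}, insert \eqref{eq:h} with $T=N^{\log N}$ into $\nu(f)=-\frac1{2\pi}\int h\Delta f$. For the last claim, take $f$ to be a bump at scale $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Condition on $z_3,\dots,z_N$. The pair $(z_1,z_2)$ has law $|x-y|^\beta\sigma(dx)\sigma(dy)$, for a finite measure $\sigma$ with a finite moment of order $\beta$. The formula $|x|^\beta=c\int(1-\cos k\cdot x)|k|^{-2-\beta}dk$ shows that $|x-y|^\beta$ is negative semidefinite on measures of total mass zero. Let $f$ be real and bounded with $\E f(z_1)=0$, and let $f_0$ be its $\sigma$-average. Then
\[
\E f(z_1)f(z_2)+f_0^2=\E(f(z_1)-f_0)(f(z_2)-f_0)\le0 .
\]

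Let $G$ be real and bounded, and subtract its conditional mean. By symmetry $\E_2G=f(z_1)$ and $\E_1G=f(z_2)$ for one such $f$. Expanding both sides gives
\[
\E(G-\E_1G)(G-\E_2G)=\E\big(G-f(z_1)-f(z_2)\big)^2-\E f(z_1)f(z_2)\ge0 .
\]
Remove the conditioning and sum over pairs. This gives $\|\mathcal LG\|^2\ge\E[G\mathcal LG]$, which is the claim about the spectrum. A function in the kernel is independent of each variable, so it is constant.

For the second bound in \eqref{eq:var}, note that $\|G-\E_1G\|\le\|G-G'\|$ for any function $G'$ of $z_2,\dots,z_N$.
\end{proof}

\subsection{Proofs of the locality estimates}
Let $\Lambda(Z)=\prod_{i<j}(z_i-z_j)$. The next lemma is our version of the weighted estimate of \cite{NO}.

\begin{lemma}\label{lem:weight}
Let $W\in C^{1,1}_{\rm loc}(\C)$ be such that $|\Lambda|^\beta\prod_je^{-W(z_j)}$ is integrable, and let $L^2$ refer to the corresponding probability measure. Suppose that $\Delta W\ge\kappa^2$ on a bounded open set $\Omega$, and that $G\in L^2$ depends only on the particles outside $\Omega$. For $\lambda,s>0$ there are a symmetric $u\in L^2$ and $\alpha=(\alpha_1,\dots,\alpha_N)\in L^2$ with the following properties.
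\begin{enumerate}
\item[(i)] $\db_j(\Lambda u)=\Lambda\alpha_j$ in $\mathcal D'(\C^N)$. For almost every $(z_2,\dots,z_N)$, $\db_1u=\alpha_1$ in $\mathcal D'(\C)$.
\item[(ii)] If $H$ is locally Lipschitz and $H,\nabla H\in L^2$, then
\[
\langle G,H\rangle=\sum_j\langle\alpha_j,\db_jH\rangle+\lambda\langle u,H\rangle .
\]
\item[(iii)] With $a=\lambda^{-1/2}$ we have $\lambda\|u\|\le\|G\|$, $\|\alpha\|\le a\|G\|$, and
\[
\sum_j\big\|\alpha_j\one_{\{\dist(z_j,\Omega^c)\ge s\}}\big\|^2\le16a^2e^{-\kappa s}\|G\|^2 .
\]
\end{enumerate}
If $W$ is smooth and $\Delta W\ge\kappa^2$ on all of $\C$, then \textnormal{(iii)} holds with $a=3/\kappa$.
\end{lemma}

\begin{proof}
\emph{Step 1: regularisation.} Fix a smooth convex function $\vartheta$ that is constant on $(-\infty,-3]$ and has $\vartheta(t)=t$ for $t\ge-1$. The function $\ell_\varepsilon(z)=\varepsilon^{-1}\vartheta(\varepsilon\log|z|)$ is smooth, tends to $\log|z|$ as $\varepsilon\to0$, and satisfies
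\begin{equation}\label{eq:ell}
\log|z|\le\ell_\varepsilon\le\log_+|z|,\qquad 0\le|z|^2\Delta\ell_\varepsilon\le C\varepsilon .
\end{equation}
Put
\[
\phi_\varepsilon=\sum_jW(z_j)+(2-\beta)\sum_{i<j}\ell_\varepsilon(z_i-z_j)+\text{const},
\]
and let $\phi\le\phi_\varepsilon$ be its limit. We choose the constant so that $|\Lambda|^2e^{-\phi}$ is the probability density. Write $(\cdot,\cdot)$ and $\|\cdot\|_\varepsilon$ for the inner product and norm of $L^2(e^{-\phi_\varepsilon})$.

Apply the Lax--Milgram theorem in the space of $\Psi$ with $\Psi,\db\Psi\in L^2(e^{-\phi_\varepsilon})$. It gives a unique $\Psi$ such that, with $B_j=\db_j\Psi$,
\begin{equation}\label{eq:weak}
\sum_j(B_j,\db_j\Psi')+\lambda(\Psi,\Psi')=(\Lambda G,\Psi')
\end{equation}
for all $\Psi'$ in that space. It is antisymmetric by uniqueness. Taking $\Psi'=\Psi$ gives $\lambda\|\Psi\|_\varepsilon\le\|G\|$ and $\|B\|_\varepsilon\le\lambda^{-1/2}\|G\|$.

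Under the global hypothesis, the complex Hessian of $\phi_\varepsilon$ is at least $\kappa^2/4$. H\"ormander's estimate \cite[Lemma 4.4.1]{Ho} then says that the part $\Psi^\perp$ of $\Psi$ orthogonal to holomorphic functions satisfies $\|\Psi^\perp\|_\varepsilon^2\le8\kappa^{-2}\|B\|_\varepsilon^2$. Taking $\Psi'=\Psi^\perp$ gives $\|B\|_\varepsilon\le3\|G\|/\kappa$.

\emph{Step 2: the weighted estimate.} Let $\delta_j=-\partial_j+\partial_j\phi_\varepsilon$ be the formal adjoint of $\db_j$. Then $\sum_j\delta_jB_j+\lambda\Psi=\Lambda G$, so $\Psi\in H^2_{\rm loc}$. For $f\in H^1_{\rm loc}$ and compactly supported $g\in H^1$,
\[
(\delta_jf,\delta_ig)=(\db_if,\db_jg)+((\db_i\partial_j\phi_\varepsilon)f,g).
\]

Let $\xi\ge0$ be Lipschitz with compact support in $\Omega$. Let $\chi\in C_c^\infty(\C^N)$ be real, and put $\xi_i=\xi(z_i)$ and $\eta_i=\xi_i\chi$. Pair the equation with $\delta_i(\eta_i^2B_i)$. The right-hand side vanishes, because $\db_i(\Lambda G)=0$ where $z_i\in\Omega$. Since $\db_iB_j=\db_jB_i$, taking real parts gives
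\begin{multline}\label{eq:bochner}
\sum_j\|\db_j(\eta_iB_i)\|_\varepsilon^2+\lambda\|\eta_iB_i\|_\varepsilon^2+\re\sum_j\big((\db_i\partial_j\phi_\varepsilon)B_j,\eta_i^2B_i\big)\\
=\sum_j\|B_i\db_j\eta_i\|_\varepsilon^2 .
\end{multline}

Sum over $i$. The one-body part of the Hessian contributes at least $\frac{\kappa^2}4\sum_i\|\eta_iB_i\|_\varepsilon^2$. The pair $i<j$ contributes the integral of
\[
\frac{2-\beta}4\,\chi^2\,\Delta\ell_\varepsilon(z_i-z_j)\Big(|\xi_iB_i-\xi_jB_j|^2-(\xi_i-\xi_j)^2\re B_i\bar B_j\Big),
\]
which by \eqref{eq:ell} is at least $-C\varepsilon\|\nabla\xi\|_\infty^2\chi^2|B_i||B_j|$. Drop the first two terms of \eqref{eq:bochner} and let $\chi\to1$ by dilation. We obtain
\begin{equation}\label{eq:agmon}
\sum_i\int\big(\kappa^2\xi^2-|\nabla\xi|^2\big)(z_i)\,|B_i|^2e^{-\phi_\varepsilon}\le C\varepsilon N\|\nabla\xi\|_\infty^2\|B\|_\varepsilon^2 .
\end{equation}
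Choose $\xi=\big(e^{\kappa\min\{\dist(\cdot,\Omega^c),s\}/2}-2\big)_+$. Then $|\nabla\xi|^2\le\frac12\kappa^2\xi^2+2\kappa^2$, so
\[
\sum_i\|(\xi_i+2)B_i\|_\varepsilon^2\le(16+o(1))\|B\|_\varepsilon^2\qquad(\varepsilon\to0).
\]

\emph{Step 3: the limit.} Along a sequence $\varepsilon\to0$, the functions $\Psi e^{-\phi_\varepsilon/2}$ and $B_je^{-\phi_\varepsilon/2}$ converge weakly in $L^2(\C^N)$. Write the limits as $\Lambda ue^{-\phi/2}$ and $\Lambda\alpha_je^{-\phi/2}$. Lower semicontinuity gives (iii). Dominated convergence in \eqref{eq:weak} with $\Psi'=\Lambda H$ gives (ii). The functions $e^{\phi_\varepsilon/2}$ converge pointwise and are locally uniformly bounded, which gives the first part of (i).

For the second part, work on the open set where $z_2,\dots,z_N$ are distinct. There $|\Lambda|^{-\beta}$ is locally integrable, hence so are $u$ and $\alpha_1$. The identity $\db_1u=\alpha_1$ holds off the hyperplanes $z_1=z_j$. Let $\tau$ be a test function supported near a point of one of them, say $z_1=z_2$. Let $\chi_\delta$ be a radial cutoff that vanishes on $B_\delta$ and equals $1$ off $B_{2\delta}$. Inserting $\chi_\delta(z_1-z_2)$ produces the error
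\[
\int u\,\tau\,(\db\chi_\delta)(z_1-z_2)\,dZ .
\]
Under the exchange of $z_1$ and $z_2$, the function $u$ is even and the last factor is odd. We may therefore replace $\tau$ by its odd part, which is $O(\delta)$ on the domain of integration. The error is then bounded by the integral of $C|u|$ over a compact part of $\{|z_1-z_2|\le2\delta\}$, and tends to zero. Fubini's theorem completes the proof.
\end{proof}

In (ii), the term $\lambda u$ approximates the holomorphic part of $G$. To make it nearly constant, we let particles leak to infinity with a very small probability.

\begin{proof}[Proof of Theorem \ref{thm:screen}]
We may assume that $G,H$ are real, $|G|\le1$, $|H|+|\nabla H|\le1$ and $\E H=0$. Let $T\ge N^{C_0}$, with $C_0$ large.

\emph{Step 1: the leak.} Fix a smooth function $\omega>0$ that equals $1$ on $S$ and is comparable to $\jz^{\beta-3}$. Let $\widetilde\PP$ be the gas with one-body weight
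\[
e^{-W}=e^{-\beta NV}\big(e^{-\beta NU}+\omega/T\big).
\]
Inside $S$ we have $\Delta W\ge\kappa^2$ with $\kappa=c\sqrt N$. Changing the weight in one variable at a time and using \eqref{eq:BM}, we find $\widetilde{\mathcal Z}/\mathcal Z\le(1+CN^2/T)^N$. Since $d\PP/d\widetilde\PP\le\widetilde{\mathcal Z}/\mathcal Z$, it follows that
\[
\PP\le2\widetilde\PP,\qquad \widetilde\E\big(d\PP/d\widetilde\PP-1\big)^2\le N^C/T .
\]
Apply Lemma \ref{lem:weight} to $\widetilde\PP$ with $\Omega=S_s$. In this proof $\|u\|$ and $\|\alpha\|$ refer to $\widetilde\PP$. We obtain
\begin{equation}\label{eq:step1}
|\E[GH]|\le N^C\big(\lambda^{-1/2}e^{-\kappa s/2}+T^{-1/2}\big)+\lambda|\E[uH]| .
\end{equation}

\emph{Step 2: a one-particle inequality.} We claim that, for some constant $C_1$,
\begin{equation}\label{eq:step2}
\E|u-\E_1u|\le T^{C_1}\|\alpha\|+N^CT^{-1/2}\|u\| .
\end{equation}
Put $\tilde q=q_1+\omega e^{-\beta h_1}/(TI_1)$. On the good event of Lemma \ref{lem:pot},
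\[
1/\tilde q(z)\le T^C\jz^3\Big(1+\sum_j|z-z_j|^{-\beta}\Big).
\]
So, except for a set of $(z_2,\dots,z_N)$ of probability $N^C/T$,
\begin{equation}\label{eq:good}
\int_{B_{2L}}1/\tilde q\le T^CL^5\qquad\text{for all }L\ge1 .
\end{equation}
By Cauchy--Schwarz, the exceptional set contributes at most $N^CT^{-1/2}\|u\|$ to \eqref{eq:step2}.

Fix $(z_2,\dots,z_N)$ satisfying \eqref{eq:good} and Lemma \ref{lem:weight}(i), and regard $u$ as a function of $z=z_1$. Let $\chi$ be a cutoff that equals $1$ on $B_L$, is supported in $B_{2L}$, and has $|\nabla\chi|\le C/L$. By the Cauchy--Pompeiu formula there is a constant $u_0$ with
\[
\chi u(z)-u_0=\frac1\pi\int\frac{(\chi\alpha_1)(x)}{z-x}\,dx+\frac1\pi\int\frac{z\,(u\db\chi)(x)}{x(z-x)}\,dx .
\]
From \eqref{eq:BM},
\[
\int\frac{q_1(z)}{|z-x|}\,dz\le N^C,\qquad \int\frac{|z|\,q_1(z)}{|z-x|}\,dz\le N^C\langle x\rangle^{-3/4},\qquad \int_{|z|>L}q_1\le \frac{N^C}L .
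\]
Together with \eqref{eq:good} and Cauchy--Schwarz, these bounds give
\[
\int|u-u_0|\,q_1\le T^C\Big(L^{5/2}\|\alpha_1\|_{L^2(\tilde q)}+L^{-1/4}\|u\|_{L^2(\tilde q)}\Big).
\]
For any function $f$ on $\C^N$ we have $\E\|f\|^2_{L^2(\tilde q)}\le2\widetilde\E|f|^2$. Taking $L$ to be a large power of $T$ proves \eqref{eq:step2}.

\emph{Step 3: conclusion.} The operator $e^{-t\mathcal L}=e^{-tN}\exp(t\sum_j\E_j)$ is a contraction on $L^\infty$. By Proposition \ref{prop:gap}, it reduces the $L^2(\PP)$ norm of $H$ by a factor $e^{-t}$. Write $H=e^{-t\mathcal L}H+\mathcal L\int_0^te^{-t'\mathcal L}H\,dt'$ with $t=\log T$, and move $\mathcal L$ onto $u$. Then
\[
|\E[uH]|\le2T^{-1}\|u\|+N\log T\;\E|u-\E_1u| .
\]
Take $\lambda=T^{-2C_1-2}$. Now \eqref{eq:step1}, \eqref{eq:step2} and Lemma \ref{lem:weight}(iii) yield
\[
|\E[GH]|\le N^C\big(T^{C_1+1}e^{-\kappa s/2}+T^{-1/3}\big).
\]
Choose $T=\exp(\kappa s/(4C_1+4))$. If this is smaller than $N^{C_0}$, the theorem is trivial.
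\end{proof}

Now let $Q$ be as in Theorem \ref{thm:radial}, and write $F$ for $F_1$. Let $\mathsf M$ be the $L^2$ norm of $(1+n_r)^p$ for the rescaled configuration. Then $\mathsf M\prec1$ by Proposition \ref{prop:unif}.

Put $G^\theta(Z)=G(e^{-i\theta}Z)$. Let $\Pi_k$ be the orthogonal projection onto symmetric holomorphic polynomials that are homogeneous of degree $k$, and let $\Pi=\sum_{k\ge0}\Pi_k$. By rotation invariance, these projections are mutually orthogonal and commute with rotations, and the range of $\Pi$ contains every symmetric entire function in $L^2$. For real $G\in L^2$ define
\[
\mathsf a(\theta)=\langle(1-\Pi)F,G^\theta\rangle,\qquad \mathsf b=\im\mathsf a,\qquad \mathsf p_k=\langle\Pi_kF,\Pi_kG\rangle .
\]

\begin{lemma}\label{lem:WH}
We have $|\mathsf a|\le\mathsf M\|G\|$ and $|\mathsf a'|\le C\sqrt N\mathsf M\|G\|$. If $G^\theta$ depends only on the particles outside $B(1,s)$, then
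\begin{equation}\label{eq:adecay}
|\mathsf a(\theta)|\le C\mathsf M\|G\|\,e^{Cr-cs\sqrt N}.
\end{equation}
Moreover $\int_{-\pi}^\pi\mathsf b=0$, and for $k\ge1$,
\begin{gather}
\mathsf p_k=-\frac i\pi\int_{-\pi}^\pi\mathsf b(\varphi)(e^{-ik\varphi}-1)\,d\varphi,\label{eq:pk}\\
\Cov(F,G^\theta)=\re\mathsf a(\theta)+\frac1{2\pi}\,\mathrm{p.v.}\!\int_{-\pi}^\pi\mathsf b(\varphi)\cot\frac{\theta-\varphi}2\,d\varphi .\label{eq:hilbert}
\end{gather}
\end{lemma}

\begin{proof}
The first two bounds follow by moving the rotation onto $F$.

Apply Lemma \ref{lem:weight} to $G^\theta$, with $W=\beta NQ$, $\kappa=c\sqrt N$ and $\Omega=B(1,s)$. Since $\|\db F\|\le C\sqrt N\mathsf M$, the quantity $|\langle G^\theta-\lambda u,F\rangle|$ is bounded by the right-hand side of \eqref{eq:adecay}, uniformly in $\lambda$. Let $v$ be a weak limit point of $\lambda u$ as $\lambda\to0$. As $\lambda\alpha\to0$, the function $\Lambda v$ is entire and antisymmetric, so $v$ is entire. By (ii), $G^\theta-v$ is orthogonal to holomorphic polynomials. Hence $v=\Pi G^\theta$, and \eqref{eq:adecay} follows.

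Finally, $\Pi_0$ is the expectation, so
\[
\Cov(F,G^\theta)-\mathsf a(\theta)=\sum_{k\ge1}\mathsf p_ke^{ik\theta}.
\]
The covariance is real, so this series has imaginary part $-\mathsf b$. Comparing Fourier coefficients gives $\int\mathsf b=0$ and \eqref{eq:pk}. The real part of the series is the conjugate function of $\mathsf b$, which is \eqref{eq:hilbert}.
\end{proof}

If $G$ is also an observable of radius $r$ and order $p$ placed at $1$, then \eqref{eq:adecay} gives, for $|\theta|\le\pi$,
\begin{equation}\label{eq:aloc}
|\mathsf a(\theta)|\le C\mathsf M^2\min\big\{1,e^{Cr-c\sqrt N|\theta|}\big\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:radial}]
First take $G=F$ in \eqref{eq:pk} and \eqref{eq:aloc}. This gives $\|\Pi_kF\|^2\prec k/N$, uniformly in $k\ge1$.

Now let $G$ be as in the theorem. We may assume it is real and centred, with $\|G\|=1$. By \eqref{eq:adecay}, $\mathsf a$ is negligible on a fixed interval $|\varphi|\le\theta_0$. Write $\cot(\varphi/2)$ as the sum of a smooth periodic function and an odd function supported in that interval, and use \eqref{eq:hilbert} at $\theta=0$. The second function gives a negligible contribution, since $|\mathsf a'|\le N^C$. By \eqref{eq:pk}, the smooth function contributes at most
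\[
C\sum_{k\ge1}k^{-2}|\mathsf p_k|\le C\sum_{k\ge1}k^{-2}\|\Pi_kF\|\prec N^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of edge universality}
For a vector field $\psi\in C_c^1(\C;\C)$ put
\[
D_\psi=\sum_j\psi(z_j)\cdot\nabla_j,\qquad K(x,y)=\re\frac{\psi(x)-\psi(y)}{x-y},\qquad A_\psi=\iint_{x\ne y}K\,d\nu\,d\nu,
\]
and
\[
\Xi\psi=\psi\cdot\nabla Q-\int_SK(\cdot,y)m(y)\,dy=\psi\cdot\nabla U+\log|\cdot|*\dv(m\psi\one_S).
\]
For bounded Lipschitz $H$, integration by parts in \eqref{eq:gas} gives the Ward identity
\begin{equation}\label{eq:ward}
\E[D_\psi H]=\Cov\Big(H,\ \beta N\nu(\Xi\psi)-\nu(\dv\psi)-\tfrac\beta2A_\psi\Big).
\end{equation}

We first show that an edge observable is almost uncorrelated with smooth quadratic statistics. Fix a disc $\mathcal B\supset\{d\le1\}$. In the next two lemmas $Q$ is regular and $F=F_\zeta$.

\begin{lemma}\label{lem:stein}
For $f\in C_c^4(\mathcal B)$ and $k\in C_c^{13}(\mathcal B\times\mathcal B)$,
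\[
\Cov(F,\nu(f))\prec N^{-1/4}\|f\|_{C^4},\qquad \Cov\Big(F,\iint_{x\ne y}k\,d\nu\,d\nu\Big)\prec N^{-1/4}\|k\|_{C^{13}} .
\]
\end{lemma}

\begin{proof}
We begin with $A_\psi$. By \eqref{eq:var},
\[
\Var A_\psi\le4N\,\E\Big|\int_{y\ne z_1}K(z_1,y)\,\nu(dy)\Big|^2 .
\]
On bounded sets, $|\nabla_y^lK|\le C\|\psi\|_{C^2}|x-y|^{-l}$ for $l\le2$. Decompose $K(z_1,\cdot)$ dyadically around $z_1$, down to the scale $N^{-1/2}$. Apply \eqref{eq:rigid} to each annular piece, and the bound on particle numbers to the innermost piece. This gives
\begin{equation}\label{eq:varA}
\Var A_\psi\prec N\|\psi\|_{C^2}^2 .
\end{equation}

Let $\|f\|_{C^4}\le1$. Let $f^S$ equal $f$ on $S$, and the bounded harmonic extension of $f|_\Gamma$ outside. Its exterior normal derivative has integral zero, so it is the normal derivative of a harmonic function $f'$ on $S$. Put $\psi=\nabla(f-f')/(2\pi m)$ on $S$. By Schauder estimates, $\psi$ has a compactly supported extension with $\|\psi\|_{C^2}\le C$.

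By construction $2\pi\dv(m\psi\one_S)=\Delta f^S$. Hence $\Xi\psi=f+e+\text{const}$, with $|e|\le C\min\{d,1\}$. Propositions \ref{prop:unif} and \ref{prop:gap} give $\Var\nu(e)\prec N^{1/2}\cdot N^{-1}$. Together with \eqref{eq:ward} and \eqref{eq:varA}, this yields
\[
\Cov(H,\nu(f))-\frac1{\beta N}\E[D_\psi H]\prec N^{-1/4}\|H\| .
\]
Since $\|F\|\prec1$ and $\|D_\psi F\|\prec N^{1/2}$, the choice $H=F$ proves the first claim.

Next take $H=(F-\E F)\nu(g)$, where $g\in C_c^4(\mathcal B)$ and $\|g\|_{C^4}\le1$. Then $\|H\|\prec1$ by \eqref{eq:rigid}, and
\[
\E[D_\psi H]=\E[\nu(g)D_\psi F]+\Cov(F,\nu(\psi\cdot\nabla g))\prec N^{1/2}.
\]
As $\E\nu(f)\prec1$, we get $\Cov(F,\nu(f)\nu(g))\prec N^{-1/4}$. Expand $k$ in a Fourier series, whose coefficients decay like the power $-13$ in four variables, and sum this bound. The diagonal term $\sum_jk(z_j,z_j)$ is covered by the first claim.
\end{proof}

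\begin{lemma}\label{lem:ani}
Let $0<\eta<1/4$ and $M\ge3/\eta$. If $\psi\in C_c^{14}$ and $|\db\psi|\le Cd_\Gamma^M$, then
\[
\Cov(F,A_\psi)\prec N^{-1/4+13\eta}.
\]
\end{lemma}

\begin{proof}
With $x_t=y+t(x-y)$, write $K=K_1+K_2$, where
\[
K_1=\re\int_0^1\partial\psi(x_t)\,dt,\qquad K_2=\re\Big(\frac{\bar x-\bar y}{x-y}\int_0^1\db\psi(x_t)\,dt\Big).
\]
Let $\delta=N^{-\eta}$. Let $\theta_\delta$ be a smooth cutoff in $x-y$ that equals $1$ on $B_{\delta/2}$ and is supported in $B_\delta$. Let $\chi(x)$ be a smooth cutoff that equals $1$ on $S_{4\delta}$ and is supported in $S_{3\delta}$. Then
\[
K=\big[K_1+K_2(1-\theta_\delta)\big]+K_2\theta_\delta(1-\chi)+K_2\theta_\delta\chi .
\]

Outside a negligible event, all particles satisfy $d\le\delta$. So the first term may be cut off to $\mathcal B\times\mathcal B$, and Lemma \ref{lem:stein} applies with $C^{13}$ norm $O(\delta^{-13})$. On the same event the second term is $O(\delta^M)$ on the support of $\nu\otimes\nu$. It therefore contributes $O(N^2\delta^M)=O(N^{-1})$ to $A_\psi$.

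In the third term replace $\theta_\delta$ by $\theta_\delta-\theta_{N^{-D}}$. By \eqref{eq:BM}, the error in $L^1(\PP)$ is at most $N^{C-2D}$. The resulting statistic depends only on the particles in $S_{2\delta}$, and its Lipschitz norm is polynomial in $N$. Its covariance with $F$ is negligible by Theorem \ref{thm:screen}. It remains to take $D$ large.
\end{proof}

We call regular potentials $Q_t=V_t+U_t$, $0\le t\le1$, a \emph{smooth family} if $S_t$ moves by a smooth isotopy, $m_t$ and $U_t$ are jointly smooth on $S_t$ and $\overline{\C\setminus S_t}$ respectively, the lower bound on $U_t$ is uniform, and $|\dot U_t|\le C\jz^2$. A dot denotes $\partial_t$.

Let $\gamma_t$ be a smooth family of positively oriented parametrisations of $\Gamma_t$ by a fixed circle, and put $\zeta_t=\gamma_t(0)$. We consider the condition
\begin{equation}\label{eq:iso}
m_t(\gamma_t(s))\,|\gamma_t'(s)|^2=1
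\end{equation}
in two situations.
\begin{itemize}
\item[(A)] Condition \eqref{eq:iso} holds for all $s$ and $t$.
\item[(B)] Condition \eqref{eq:iso} holds for $|s|\le s_0$ and all $t$. In addition $\zeta_t=1$, and the $Q_t$ satisfy the hypotheses of Theorem \ref{thm:radial} uniformly.
\end{itemize}

\begin{lemma}\label{lem:deform}
Under \textnormal{(A)} or \textnormal{(B)}, we have $\E_N^{Q_1}F_{\zeta_1}-\E_N^{Q_0}F_{\zeta_0}\prec N^{-1/4}$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and an integer $M\ge\max\{14,3/\eta\}$.

\emph{Step 1: the vector field.} The map
\[
\varphi_t(s+iy)=\sum_{k\le M}\gamma_t^{(k)}(s)\frac{(iy)^k}{k!}
\]
is a diffeomorphism from a thin periodic strip onto a neighbourhood of $\Gamma_t$, and $\db\varphi_t=O(|y|^M)$. Let $\psi^0=\dot\varphi_t\circ\varphi_t^{-1}$ near $\Gamma_t$, cut off smoothly further away. Then $\db\psi^0=O(d_\Gamma^M)$.

On $S_t$ put $e=\dot m+\dv(m\psi^0)$. The normal component of $\psi^0$ is the velocity of $\Gamma_t$, and the total mass is constant, so $\int_{S_t}e=0$. On the boundary,
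\[
e\circ\gamma_t=|\gamma_t'|^{-2}\,\partial_t\big(m_t(\gamma_t)|\gamma_t'|^2\big),
\]
which vanishes where \eqref{eq:iso} is imposed.

Solving for Taylor coefficients in the normal variable, we find $f\in C^\infty(S_t)$ with
\[
f=\tfrac12\,e|_\Gamma\,d_\Gamma^2+O(d_\Gamma^3),\qquad e-\Delta f=O(d_\Gamma^{M+2}).
\]
The function $(e-\Delta f)\one_{S_t}$ is $C^{M+1}$ and has integral zero. It is therefore the divergence of a $C^{M+1}$ field $v$ supported in $S_t$. To see this, pull it back to a disc as a $2$-form and apply Bogovski\u{\i}'s integral formula \cite[Section III.3]{Ga}.

Put $\psi=\psi^0-v/m$. Then $\db\psi=O(d_\Gamma^M)$ and
\[
\partial_t(m\one_{S_t})+\dv(m\psi\one_{S_t})=\Delta(f\one_{S_t}).
\]
Hence $g:=\dot Q+\Xi\psi$ equals $2\pi f$ on $S_t$ and $\dot U+\psi^0\cdot\nabla U$ outside. Near $\Gamma_t$ the latter is $\partial_t(U_t\circ\varphi_t)\circ\varphi_t^{-1}$, and on the exterior side
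\[
U_t\circ\varphi_t=\pi\,m_t(\gamma_t)|\gamma_t'|^2y^2+O(|y|^3),
\]
smoothly in $t$. Thus $|g|\le Cd_\Gamma^2$ everywhere. Moreover $|g|\le Cd_\Gamma^3$ holds everywhere in case (A), and on a fixed disc $B(1,c_0)$ in case (B). All these bounds are uniform in $t$.

\emph{Step 2: differentiation.} By \eqref{eq:iso} at $s=0$, the rescaling at $\zeta_t$ is
\[
x_t(z)=i\sqrt N\,(z-\zeta_t)/\gamma_t'(0).
\]
At $\zeta_t$ we have $\psi=\dot\zeta_t$, $\partial\psi=\dot\gamma_t'(0)/\gamma_t'(0)$ and $\db\psi=0$. It follows that $(\partial_t+\psi\cdot\nabla)x_t=O(\sqrt N|z-\zeta_t|^2)$. Writing $F$ for $F_{\zeta_t}$, we obtain $\E[\dot F+D_\psi F]\prec N^{-1/2}$.

By \eqref{eq:ward},
\begin{align*}
\frac d{dt}\E F&=\E\dot F-\beta N\Cov(F,\nu(\dot Q))\\
&=\E[\dot F+D_\psi F]+\Cov\big(F,\nu(\dv\psi)+\tfrac\beta2A_\psi\big)-\beta N\Cov(F,\nu(g)).
\end{align*}
The middle term is $\prec N^{-1/4+13\eta}$ by Lemmas \ref{lem:stein} and \ref{lem:ani}.

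\emph{Step 3: the remainder.} Put $s_N=N^{-1/2}\log^5N$. Let $\chi$ be a Lipschitz cutoff that equals $1$ on $S_{3s_N}$ and is supported in $S_{2s_N}$. By Theorem \ref{thm:screen}, $\Cov(F,\nu(\chi g))$ is negligible.

The expected number of particles within $3s_N$ of $\Gamma$ is $\prec N^{1/2}$. Particles further outside contribute negligibly, by \eqref{eq:BM}. So if $|g|\le Cd_\Gamma^k$ on a set $\Omega$, then \eqref{eq:var} gives
\[
N\big(\Var\nu((1-\chi)g\one_\Omega)\big)^{1/2}\prec N^{5/4-k/2}.
\]
For $k=3$ this is $N^{-1/4}$, and Cauchy--Schwarz bounds the covariance with $F$. That settles case (A), and the part $\Omega=B(1,c_0)$ in case (B). For the remaining part in case (B), take $k=2$, which gives $N^{1/4}$. Theorem \ref{thm:radial} supplies a further factor $N^{-1/2}$.

Integrating in $t$ proves the lemma, since $\eta$ is arbitrary.
\end{proof}

It remains to change the number of particles. Let $b$ be a smooth radial probability density with compact support in $B_1$, and put
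\[
Q^\rho=\tfrac12\pi\rho|z|^2+(1-\pi\rho)\log|\cdot|*b .
\]
Then $\Delta Q^\rho/2\pi=\rho+(1-\pi\rho)b$. Given a compact interval of values $\rho>0$, this is bounded below by a positive constant once $\sup b$ is close enough to $1/\pi$. With such a choice, $Q^\rho$ satisfies the hypotheses of Theorem \ref{thm:radial} and has $m=\rho$ on the unit circle. The Ginibre potential is $Q^{1/\pi}$.

\begin{lemma}\label{lem:insert}
If $(N+1)\rho'=N\rho$, then $\E_{N+1}^{Q^{\rho'}}F_1-\E_N^{Q^\rho}F_1=O(N^{-2})$.
\end{lemma}

\begin{proof}
Write $\E^+$ and $\E$ for the two expectations, and label the extra particle $z_0$. The two rescalings at $1$ coincide. Put $b_s=s^{-2}b(\cdot/s)$ and $L_s=\log|\cdot|*b_s$. Then
\[
(N+1)Q^{\rho'}=NQ^\rho+L_1 .
\]
Also $L_s\ge\max\{\log|z|,\log s-C\}$, and $L_s=\log|z|$ outside any centred disc containing the support of $b_s$.

Let $s=N^{-D}$ with $D$ large. Let $m$ be the density of $Q^\rho$, and define
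\[
Y_i=\sum_{j\ne i}(L_1-L_s)(z_j)-N\int(L_1-L_s)\,m .
\]
By \eqref{eq:rigid}, $|Y_0|\le\log^3N$ outside a negligible event, for both gases. Let $\theta$ be a Lipschitz cutoff that equals $1$ on $[-\log^3N,\log^3N]$ and is supported in twice that interval. Set
\[
H=\sum_{i=0}^Nb_{s^2}(z_i)\,\theta(Y_i)\,e^{\beta Y_i}.
\]
This function depends only on the particles in a fixed compact subset of $B_1$, and $|H|+|\nabla H|\le e^{C\log^3N}$.

On the good event of Lemma \ref{lem:pot} with $T=N^{\log N}$, we have $q_0\ge T^{-C}$ on $S$ outside the discs $B(z_j,T^{-3})$. Integrating over $z_0$ first, we find $\E^+H\ge e^{-C\log^3N}$. By Theorem \ref{thm:screen}, the difference $\E^+F_1-\E^+[F_1H]/\E^+H$ is negligible.

By symmetry, the last quotient equals $\E[F_1w]/\E w$, where
\[
w(z_1,\dots,z_N)=\theta(Y_0)\int\prod_{j=1}^N\Big(|z_j-z_0|\,e^{-L_s(z_j)}\Big)^\beta\,\mu(dz_0)
\]
and $\mu$ is a probability measure on $B_{s^2}$. We always have $0\le w\le1+CNs$. If $\theta(Y_0)=1$ and no $z_j$ lies in $B_s$, then also $w\ge1-CNs$. By \eqref{eq:BM}, it follows that $\E|w-1|\le N^Cs$, with $C$ independent of $D$. Since $|F_1|\le(N+1)^p$, a large $D$ gives the claim.
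\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal E_N$ denote $\E_NF_1$ for the Ginibre potential.

\emph{Step 1: radial potentials.} Let $\rho_t=(1-t)/\pi+t\rho$. Choose a smooth family of parametrisations of the unit circle with $\gamma_t(s)=\exp(is/\sqrt{\rho_t})$ for $|s|\le s_0$. Case (B) of Lemma \ref{lem:deform}, applied to $Q^{\rho_t}$, gives
\begin{equation}\label{eq:rad}
\E_N^{Q^\rho}F_1-\mathcal E_N\prec N^{-1/4},
\end{equation}
uniformly for $\rho$ in the chosen compact interval, which we take to contain $[1/\pi,2/\pi]$.

\emph{Step 2: general potentials.} Let $Q$ be regular. Put $\ell=\int_\Gamma\sqrt m\,ds$ and $\rho=(\ell/2\pi)^2$, so that $Q^\rho$ has the same length. By Proposition \ref{prop:unif}, changing $U$ outside a large disc has a negligible effect. We may thus assume that $U$ agrees there with the corresponding function $U^\rho$ of $Q^\rho$.

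Choose a compactly supported smooth isotopy $\Phi_t$ of $\C$ with $\Phi_0=\mathrm{id}$ and $\Phi_1(\overline{B_1})=S$. Put $S_t=\Phi_t(\overline{B_1})$, and take any smooth family of positive densities on $S_t$ that joins the two given ones. We correct this family twice.

First multiply by the constant that makes the length equal to $\ell$, and call the result $\tilde m_t$. Next put $m_t=(1+c_t\chi_t)\tilde m_t$, where $\chi_t=\chi\circ\Phi_t^{-1}$, $\chi\in C_c^\infty(B_1;[0,1])$, and $c_t$ makes the mass equal to $1$. If $\chi=1$ outside a thin enough collar, then $\int(1-\chi_t)\tilde m_t<1$ for all $t$. Hence $c_t>-1$ and $m_t>0$. Neither correction changes the endpoints.

Finally, let $U_t$ be $\big((1-t)U^\rho+tU\circ\Phi_1\big)\circ\Phi_t^{-1}$ times a smooth positive factor that restores condition (3) of regularity. The factor can be taken equal to $1$ for $t\in\{0,1\}$ and for large $|z|$.

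This is a smooth family of constant length. Parametrise $\Gamma_t$ by arclength for $\sqrt{m_t}\,ds$, starting from $\Phi_t(\Phi_1^{-1}\zeta)$. Case (A) of Lemma \ref{lem:deform}, rotation invariance and \eqref{eq:rad} give
\[
\E_N^QF_\zeta-\mathcal E_N\prec N^{-1/4},
\]
uniformly in $\zeta$.

\emph{Step 3: the limit.} Let $N\le N'\le2N$. Apply Lemma \ref{lem:insert} with $n$ particles and $\rho=N'/(\pi n)$, for $N\le n<N'$. Together with \eqref{eq:rad}, this gives $\mathcal E_{N'}-\mathcal E_N\prec N^{-1/4}$. Summing over dyadic values of $N$ shows that $\mathcal E_N$ converges at the same rate.

Powers of Lipschitz linear statistics are multiples of observables. So local particle numbers have bounded moments, and the rescaled processes are tight. Their Laplace functionals converge, so they have a limit in law, which we call $\Edge$. Observables are vaguely continuous and uniformly integrable. Hence $\lim\mathcal E_N=\E_{\Edge}F$, and \eqref{eq:main} follows.

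With $R=\sqrt{N/\pi}$, rotation by the angle $y/R$ preserves the Ginibre gas. It acts on bounded rescaled sets as $x\mapsto x+iy+O(1/R)$. This proves the translation invariance.
\end{proof}

\subsection{Proofs of the applications}

\begin{proof}[Proof of Corollary \ref{cor:neutral}]
Apply \eqref{eq:main} to the Ginibre potential with $N=\lceil\exp(r^{1/4})\rceil$. By \eqref{eq:rigid}, the mean of $\sum_jf(x_j/r)$ differs by $O(\log^2N)=O(r^{1/2})$ from the integral of $f(\cdot/r)$ over the rescaled droplet $B(-R,R)$. Replacing this disc by the half-plane costs $O(r^3/R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:janco}]
We use Lemma \ref{lem:WH}, noting that $G_{e^{i\theta}}=(G_1)^\theta$. The radius is now fixed, so $\mathsf M\le C$ by Theorem \ref{thm:main}. By \eqref{eq:aloc},
\[
|\mathsf a(\varphi)|\le Ce^{-cR|\varphi|},\qquad |\mathsf a'|\le CR .
\]
Let $|\theta|\le\pi$ and put $J=\int_{-\pi}^\pi\varphi\,\mathsf b(\varphi)\,d\varphi$. Since $\int\mathsf b=0$, we may subtract $\cot(\theta/2)$ from the kernel in \eqref{eq:hilbert}. For $|\varphi|\le|\theta|/2$,
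\[
\cot\frac{\theta-\varphi}2-\cot\frac\theta2=\frac{\varphi}{2\sin^2(\theta/2)}+O\Big(\frac{\varphi^2}{|\theta|^3}\Big).
\]
The other values of $\varphi$ contribute $O(e^{-cy})$, where the bound on $\mathsf a'$ controls the principal value. Also, \eqref{eq:pk} gives $\mathsf p_1=-J/\pi+O(R^{-3})$. Hence
\begin{equation}\label{eq:p1}
\Cov(F_1,G_{e^{i\theta}})=\frac{J}{4\pi\sin^2(\theta/2)}+O(y^{-3})=-\frac{R^2\mathsf p_1}{y^2}+O(y^{-3}).
\end{equation}

The range of $\Pi_1$ is spanned by $\Sigma=\sum_jz_j$. Since $\Lambda$ is translation invariant, integration by parts gives
\[
\E\sum_j\partial_jH=\frac{\beta N}2\langle H,\Sigma\rangle .
\]
Taking $H=\Sigma$ shows that $\|\Sigma\|^2=2/\beta$. For $H=F_1$, the left-hand side equals
\[
\frac R2\,\E\Big(\partial_\perp F-i\sum_j\frac{\partial F}{\partial(\im x_j)}\Big)_1 .
\]
By rotation invariance, the second term in the bracket has mean $O(1/R)$. The same holds for $G$. Using $N=\pi R^2$, we find
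\[
\mathsf p_1=\frac{\langle F_1,\Sigma\rangle\langle\Sigma,G_1\rangle}{\|\Sigma\|^2}=\frac{\E(\partial_\perp F)_1\;\E(\partial_\perp G)_1}{2\pi^2\beta R^2}+O(R^{-3}).
\]
With \eqref{eq:p1}, this proves \eqref{eq:jancoN}. To obtain \eqref{eq:janco}, keep $R\theta$ fixed and let $N\to\infty$. All the functions involved are continuous and uniformly integrable, so their expectations converge.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} Y. Ameur, A localization theorem for the planar Coulomb gas in an external field, \emph{Electron. J. Probab.} 26 (2021).

\bibitem{AC} Y. Ameur and J. Cronvall, Szeg\H{o} type asymptotics for the reproducing kernel in spaces of full-plane weighted polynomials, \emph{Comm. Math. Phys.} 398 (2023).

\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov, Random normal matrices and Ward identities, \emph{Ann. Probab.} 43 (2015).

\bibitem{AKM} Y. Ameur, N.-G. Kang and N. Makarov, Rescaling Ward identities in the random normal matrix model, \emph{Constr. Approx.} 50 (2019).

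\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant, Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid, \emph{Ann. of Math.} 199 (2024).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, \emph{Adv. Theor. Math. Phys.} 23 (2019).

\bibitem{BL} J. Boursier and T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

\bibitem{CFTW} T. Can, P. J. Forrester, G. T\'ellez and P. Wiegmann, Singular behavior at the edge of Laughlin states, \emph{Phys. Rev. B} 89 (2014).

\bibitem{Ch} D. Chafa\"i, An optimal Poincar\'e inequality for the complex Ginibre log-gas, arXiv:2608.19358.

\bibitem{CW} J. Cronvall and A. Wennman, A direct approach to soft and hard edge universality for random normal matrices, arXiv:2511.18628.

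\bibitem{FH} P. J. Forrester and G. Honner, Exact statistical properties of the zeros of complex random polynomials, \emph{J. Phys. A} 32 (1999).

\bibitem{FJ} P. J. Forrester and B. Jancovici, Two-dimensional one-component plasma in a quadrupolar field, \emph{Int. J. Mod. Phys. A} 11 (1996).

\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{HW} H. Hedenmalm and A. Wennman, Planar orthogonal polynomials and boundary universality in the random normal matrix model, \emph{Acta Math.} 227 (2021).

\bibitem{HS} B. Helffer and J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, \emph{J. Stat. Phys.} 74 (1994).

\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{Ja} B. Jancovici, Classical Coulomb systems near a plane wall. II, \emph{J. Stat. Phys.} 29 (1982).

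\bibitem{LLZ} G. Lambert, T. Lebl\'e and O. Zeitouni, Law of large numbers for the maximum of the two-dimensional Coulomb gas potential, \emph{Electron. J. Probab.} 29 (2024).

\bibitem{Le} T. Lebl\'e, DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP, arXiv:2410.04958.

\bibitem{LS} T. Lebl\'e and S. Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{NO} F. Q. Nazar and C. Ortner, Locality of the Thomas--Fermi--von Weizs\"acker equations, \emph{Arch. Ration. Mech. Anal.} 224 (2017); arXiv:1509.06753.

\bibitem{Su} K. Suzuki, Spectral gap for unlabelled Ginibre interacting Brownian motion, arXiv:2608.17437.

\bibitem{Th} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, \emph{Comm. Pure Appl. Math.} 77 (2024).

\end{thebibliography}

\end{document}
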